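\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\title{Monomers and Exact Scaling at the Freezing\\ Transition of the Hexagonal Dimer Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the hexagonal dimer model near its transition to the frozen phase, with monomers admitted at a small activity $z$. We prove that, up to explicit scale factors, the free energy takes the form $z^{6/5}\Phi(\tau z^{-4/5})$, where $\tau$ is the distance from the transition and $\Phi$ is one smooth function for all anisotropies. The law may be differentiated any number of times. The divergence of the specific heat is replaced by a peak of height of order $z^{-2/5}$, and the longitudinal correlation length is of exact order $z^{-4/5}$.
\end{abstract}

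\section{Introduction}

Close-packed dimers on a planar lattice are free fermions. Hayn and Plechko [1] derive this by Grassmann integration and apply it to the hexagonal lattice with bond weights $t_1,t_2,t_3$. That model freezes when $t_3>t_1+t_2$, and its specific heat diverges as $(T-T_c)^{-1/2}$ from the unfrozen side. The transition was discovered by Kasteleyn [2] and is reviewed in [3]. The theory now extends to all periodic bipartite planar lattices [4] and to weakly interacting dimers [5]. All of these results assume close packing.

Once monomers are admitted, the free-fermion solution is lost, and for general planar graphs the counting problem is \#P-complete [6]. Heilmann and Lieb [7] showed that any monomer activity $z>0$ removes the transition. Correlations then decay exponentially [8], at a rate at least of order $z$ [9]. These theorems do not say how the singularity is restored as $z\to0$. Scaling arguments predict a crossover at $z\sim|T-T_c|^{5/4}$. This exponent was obtained by Huse and Fisher [10] for dislocations in an array of domain walls, and by Fouet, Tchernyshyov and Mila [11] for a spin chain at saturation; see also [12]. The rounded peak of the hexagonal model has recently been studied numerically, in connection with a frustrated Heisenberg magnet [13]. We know of no earlier proof of the exponents or of the existence of a scaling function.

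In this paper we prove both. Put $t_3=1$, $\tau=\ln(t_1+t_2)$ and $D=t_1t_2/(t_1+t_2)^2$, and let $f$ be the logarithm of the partition function per unit cell. The main result is that, as $z\to0$ at any fixed ratio $t_1/t_2$,
\begin{equation}\label{main}
f=D^{-1/5}z^{6/5}\,\bigl[\Phi(x)+o(1)\bigr],\qquad x=D^{-1/5}\,\tau\,z^{-4/5},
\end{equation}
uniformly for bounded $x$, together with all derivatives in $\tau$ and $\ln z$. The function $\Phi$ is the pressure of a gas of mutually avoiding Brownian paths with free ends. We first bound $f$ by the free-fermion solution at a shifted temperature. We then show that correlations along the frozen bonds decay at a rate of order $z^2/f$ or faster. This is the central step. It reduces the lattice to strips of bounded rescaled height, in which the continuum limit can be taken directly.

\section{Monomer ratios}

We collect here the general facts to be used. Let $H$ be a finite bipartite graph with black and white vertices, bond weights $t_e>0$ and monomer activities $z_v$. The weight of a matching is the product of $t_e$ over its dimers and of $z_v$ over the uncovered vertices. Let $Z(H)$ be the sum of these weights, and put $R_u(H)=Z(H-u)/Z(H)$. Summing over the states of the vertex $u$ gives
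\begin{equation}\label{rec}
\frac1{R_u(H)}=z_u+\sum_{v\sim u}t_{uv}\,R_v(H-u).
\end{equation}
By induction, $Z\ne0$ and $\mathrm{Re}\,R_u>0$ whenever all $\mathrm{Re}\,z_v>0$ [7].

Now let the activities be positive. For $u\neq v$ there is the identity [7]
\begin{equation}\label{HL}
Z(H)Z(H-u-v)-Z(H-u)Z(H-v)=\pm\sum_{\gamma}t(\gamma)\,Z(H-\gamma)^2 .
\end{equation}
Here $\gamma$ runs over the self-avoiding paths from $u$ to $v$, $t(\gamma)$ is the product of their bond weights, and the sign is plus for opposite colours and minus for equal colours. This gives a \emph{monotonicity rule}. The ratio $R_u$ decreases if we delete another vertex of the colour of $u$, or raise the activity of any vertex of that colour. It increases if we raise the activity of a vertex of the opposite colour.

We also use disagreement paths, as in [8]. Let $H'$ be an induced subgraph of $H$ containing $u$. Draw independent Gibbs matchings $M$ of $H-u$ and $M'$ of $H'$. The \emph{trace} is the path which starts at $u$ and follows dimers of $M'$, $M$, $M'$, \dots\ for as long as possible. If it stays in $H'$, exchanging the two matchings along it produces matchings of $H$ and $H'-u$. This map is injective and preserves the product of the weights, so
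\begin{equation}\label{switch}
R_u(H')\ \ge\ \mathrm{Prob}(\text{the trace stays in }H')\;R_u(H).
\end{equation}
For $H'=H$, the trace is a given path $\gamma$ from $u$ to $v\ne u$ with probability $z_v\,t(\gamma)Z(H-\gamma)^2/[Z(H)Z(H-u)]$. If $m_v$ is the indicator of a monomer at $v$, then (\ref{HL}) becomes
\begin{equation}\label{cov}
|\Cov(m_u,m_v)|=\langle m_u\rangle\;\mathrm{Prob}(\text{the trace ends at }v).
\end{equation}

\section{The monomer-dimer problem}

We divide the hexagonal lattice into cells $(j,l)$ and call $j$ the level. A cell consists of a black vertex $b_{j,l}$ and a white vertex $w_{j,l}$, joined by a bond of weight $t_3=1$. The vertex $w_{j,l}$ is also joined to $b_{j+1,l}$ and $b_{j+1,l+1}$, with the weights
\begin{equation}
t_1=e^{\tau}(1-p),\qquad t_2=e^{\tau}p .
\end{equation}
We fix $0<p<1$, so that $D=p(1-p)$. Every monomer has activity $z>0$. A general $t_3$ is restored by the substitution $t_\alpha\to t_\alpha/t_3$, $z\to z/\sqrt{t_3}$.

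Let $G_n$ be the cylinder $1\le j\le n$, $l\in\mathbb Z/L\mathbb Z$, with free ends and $L\geq3$. Put $Q_n=Z(G_n)$, $Q_0=1$, and
\begin{equation}
f_L=\lim_{n\to\infty}\frac{\ln Q_n}{nL},\qquad f(\tau,z)=\lim_{L\to\infty}f_L .
\end{equation}
Removing a bond changes $\ln Z$ by at most $\ln(1+t_e/z^2)$. Hence these limits exist by the usual subadditivity argument, and so does $\lim_L L^{-1}\ln Q_n$. The function $f$ is convex and increasing in $(\tau,\ln z)$. The free energy per site is $-kTf/2$.

Call a cell empty if its $t_3$ bond carries a dimer. As in the close-packed case [3], the dimers of types $t_1,t_2$ link the other cells into disjoint directed \emph{lines}. A line now begins at a black monomer and ends at a white one, possibly in the same cell. Its weight is
\begin{equation}\label{line}
z^2\,e^{\tau k}\times(\text{probability of its $k$ steps for a Bernoulli$(p)$ walk}),
\end{equation}
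and $Q_n$ is the partition function of the hard-core gas of such lines.

The close-packed solution [1,2], after one of its two momentum integrations is performed, reads
\begin{equation}\label{f0}
f_0(\tau)=\int_{-\pi}^{\pi}\frac{dq}{2\pi}\,\max\bigl(0,\ln|t_1+t_2e^{iq}|\bigr).
\end{equation}
Since $\ln|t_1+t_2e^{iq}|=\tau+\frac12\ln\bigl(1-4D\sin^2\frac q2\bigr)$, we have
\begin{equation}\label{Phi0}
\lim_{\eps\to0}\sqrt D\,\eps^{-3}f_0(\mu\eps^2)=\Phi_0(\mu):=\frac{2\sqrt2}{3\pi}\max(\mu,0)^{3/2}.
\end{equation}

\section{Free-fermion bounds}

The state of a level is the set of its cells which lie on lines. Let $N$ be the operator counting these cells. Let $T_0$ be the transfer matrix which moves all lines one step without collisions. Line ends are produced by the operator
\begin{equation}
E=\bigotimes_{l}\begin{pmatrix}1&z\\0&1\end{pmatrix},
\end{equation}
written in the basis (empty, occupied), and line beginnings by its transpose $E^{*}$. Thus $Q_n=\langle\emptyset|T^{n+1}|\emptyset\rangle$ with $T=E^{*}T_0E$. Every state is connected with $\emptyset$ in one step in both directions, so $e^{Lf_L}$ is the Perron eigenvalue of $T$.

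The matrix $T_0$ is of free-fermion type. A collision-free step preserves the order of the lines, except for a cyclic permutation when a line passes from $l=L$ to $l=1$. Hence, on $N$ lines, $T_0$ is the $N$th exterior power of $t_1+t_2S$, where $S$ is the periodic shift for odd $N$ and the antiperiodic shift for even $N$. These one-particle matrices are normal, with eigenvalues $t_1+t_2e^{iq}$. For $\sigma\ge0$ it follows that
\begin{equation}\label{T0}
\|e^{\sigma N}T_0\|\le\max\prod_q\max\bigl(1,e^\sigma|t_1+t_2e^{iq}|\bigr)=e^{Lf_0(\tau+\sigma)+o(L)},
\end{equation}
where the outer maximum is over the two sets of momenta. Filling the modes of modulus greater than one, and omitting one of them if parity requires it, shows that $T_0$ has spectral radius $e^{Lf_0(\tau)+o(L)}$. Since $T\ge T_0$ entry by entry, $f\ge f_0$.

For an upper bound, take $\sigma>0$ and factorize
\begin{equation}
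T=(e^{-\sigma N/2}E)^{*}\,(e^{\sigma N}T_0)\,(e^{-\sigma N/2}E).
\end{equation}
Each outer factor is a tensor product of $2\times2$ matrices. The squared norm $\lambda\ge1$ of one such matrix satisfies $(\lambda-1-z^2)(\lambda-e^{-\sigma})=z^2e^{-\sigma}$, so that $\lambda\le1+z^2/(1-e^{-\sigma})$. Together with (\ref{T0}), this gives, for all $\tau$ and all $z,\sigma>0$,
\begin{equation}\label{sandwich}
f_0(\tau)\ \le\ f(\tau,z)\ \le\ f_0(\tau+\sigma)+\frac{z^2}{1-e^{-\sigma}} .
\end{equation}
At $\tau=0$ the choice $\sigma=z^{4/5}$ already gives $f=O(z^{6/5})$.

\section{Reduction to strips}

Consider the contribution of one added level,
\begin{equation}
u_{n,L}=\frac1L\ln\frac{Q_n}{Q_{n-1}},\qquad u_n=\lim_{L\to\infty}u_{n,L}.
\end{equation}
We shall show that $u_n$ approaches $f$ exponentially fast, and that its derivatives grow only as powers of $n$. The first step, in the spirit of the cavity method of [14], is to express $u_{n,L}$ through a monomer ratio.

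Let $G_n^\zeta$ be the cylinder in which the black vertices of level $1$ have activity $\zeta$, and let $b$ be one of them. At $\zeta=0$ all cells of level $1$ are forced to be empty, so $Z(G_n^0)=Q_{n-1}$. By rotation invariance,
\begin{equation}\label{cavity}
u_{n,L}=\int_0^z R_b(G_n^\zeta)\,d\zeta .
\end{equation}
We apply the monotonicity rule twice. Lowering the white activities of level $n$ to zero empties that level and lowers $R_b$. Hence $u_{n,L}$ increases with $n$, and its limit must be $f_L$. Also, the integrand in (\ref{cavity}) decreases with $\zeta$. Therefore
\begin{equation}\label{rbound}
R_b(G_n)\le u_{n,L}/z\le f_L/z\qquad\text{for all }n.
\end{equation}

This bound survives arbitrary deletions on earlier levels. Let $K$ be obtained from $G_m^\zeta$ by deleting any vertices of levels at most $j$, where $1\le j<m$. Let $b$ now be a black vertex of level $j+1$. The levels above $j$ form a copy $J$ of $G_{m-j}$. Sort the matchings by the set $X$ of vertices of $J$ that are matched to level $j$. With the same coefficients $a_X\ge0$ in both sums,
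\[
Z(K)=\sum_Xa_XZ(J-X),\qquad Z(K-b)=\sum_{X\not\ni b}a_XZ(J-X-b).
\]
All vertices of $X$ are black, so $R_b(J-X)\le R_b(J)$. By (\ref{rbound}),
\begin{equation}\label{past}
R_b(K)\le f_L/z .
\end{equation}

We can now estimate how far a trace travels. Take $H=G_m^\zeta$ and $H'=G_n^\zeta$ with $n\le m$. Let the starting vertex $u\in H'$ have level $i$. It is to be black, or of either colour if $n=m$. We claim that
\begin{equation}\label{kill}
\mathrm{Prob}(\text{the trace reaches level }i+d+1)\le(1-\kappa_L)^d,\qquad
\kappa_L=\frac{z^2}{z^2+e^\tau f_L}.
\end{equation}
A trace can pass from level $j$ to level $j+1$ only through a white vertex of level $j$. For $i<j<m$, reveal the trace up to the first such vertex, $w=w_{j,l}$. All earlier vertices of the trace have level at most $j$, and the last of them is $b_{j,l}$. The next step is decided by $M$ if $u$ is black, and by $M'$ if $u$ is white. In either case, given what has been revealed, the rest of this matching is a Gibbs matching of the graph $K$ obtained from $G_m^\zeta$ by deleting the earlier vertices. The trace stops if $w$ is a monomer in it. By (\ref{rec}) and (\ref{past}), this has conditional probability
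\[
\frac{z}{z+t_1R_{b_{j+1,l}}(K-w)+t_2R_{b_{j+1,l+1}}(K-w)}\ \ge\ \kappa_L .
\]
Applying this for $j=i+1,\dots,i+d$ proves (\ref{kill}).

Take for $u$ a black vertex of level $1$. Then (\ref{switch}) and (\ref{kill}) give
\[
R_u(G_n^\zeta)\ge[1-(1-\kappa_L)^{n-1}]\,R_u(G_m^\zeta).
\]
We integrate over $\zeta$ as in (\ref{cavity}), and let first $m\to\infty$ and then $L\to\infty$. The result, valid for all $\tau$ and $z>0$, is
\begin{equation}\label{conv}
0\le f-u_n\le(1-\kappa)^{n-1}f,\qquad \kappa=\frac{z^2}{z^2+e^\tau f}.
\end{equation}

It remains to bound the derivatives of $u_n$. Fix real values $\tau_0$ and $z_0>0$, and let $(\tau,\ln z)$ vary in the complex polydisc
\[
|\tau-\tau_0|<\frac1{2n},\qquad|\ln z-\ln z_0|<1 .
\]
We may keep the bond weights at $\tau_0$ if we give the black and white vertices of level $j$ the activities $ze^{-(\tau-\tau_0)(j-1)}$ and $ze^{(\tau-\tau_0)(j-1)}$, respectively. Indeed, this leaves the weight (\ref{line}) of every line unchanged. These activities have arguments of modulus less than $3/2<\pi/2$, so their real parts are positive. By (\ref{rec}) and (\ref{cavity}), the function $u_{n,L}/z$ is then holomorphic in the polydisc and has positive real part.

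Harnack's inequality, applied on complex lines through the centre, bounds $|u_{n,L}/z|$ on the polydisc of half the size by three times its central value. Hence $|u_{n,L}|\le5f_L(\tau_0,z_0)$ there. By Vitali's theorem and Cauchy's estimates, at all real points
\begin{equation}\label{der}
\bigl|\partial_\tau^{\,k}(z\partial_z)^{k'}u_n\bigr|\le C_{kk'}\,n^k f,
\end{equation}
where the constants depend only on $k$ and $k'$.

\section{The scaling limit}

We introduce scaled variables by
\begin{equation}\label{scale}
\tau=\mu\eps^2,\qquad z=hD^{-1/4}\eps^{5/2},\qquad F_\eps(\mu,h)=\sqrt D\,\eps^{-3}f(\tau,z).
\end{equation}
Let $(\mu,\ln h)$ range over a compact square, and let $\eps$ be small. The positive constants $C,c$ below may depend on the square and on $p$, but not on $\eps$. From (\ref{Phi0}) and (\ref{sandwich}) with $\sigma=\eps^2$ we obtain
\begin{equation}\label{apriori}
F_\eps\le C,\qquad\kappa\ge c\,\eps^2 .
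\end{equation}

The limiting model is defined as follows. Let $\nu$ be the measure on paths $y(s)$ in the $(s,y)$ plane under which the initial point has Lebesgue distribution, the duration $\theta>0$ has density $h^2e^{\mu\theta}$, and the path is a standard Brownian motion. For the box $B=[0,A]\times[0,W]$ put
\begin{equation}
\Xi(A,W)=\sum_{k\ge0}\frac1{k!}\int\nu(d\gamma_1)\cdots\nu(d\gamma_k)\;
\mathbf 1[\gamma_1,\dots,\gamma_k\subset B\text{ are disjoint}] .
\end{equation}
We shall prove that
\begin{equation}\label{limit}
\lim_{\eps\to0}F_\eps(\mu,h)=F(\mu,h):=\sup_{A,W>0}\frac{\ln\Xi(A,W)}{AW}.
\end{equation}

Consider first one box. Put $n=\lfloor A\eps^{-2}\rfloor$ and $W_\eps=\lceil W\sqrt D/\eps\rceil$. Let $B_\eps$ consist of the cells with $1\le j\le n$ and $0<l-pj\le W_\eps$. We map a cell to the point $(\eps^2j,\ \eps(l-pj)/\sqrt D)$ and interpolate the lines linearly. A cell has area $\eps^3/\sqrt D$, a step lasts $\eps^2$, and $z^2$ equals $h^2$ times the product of these two numbers. By Donsker's theorem, the weights (\ref{line}) of the lines in $B_\eps$ converge weakly to the restriction of $\nu$ to paths in $B$, which is a finite measure.

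The distance between two lines changes by at most one per step, so they share a cell exactly when their interpolations meet. For almost every pair of limiting paths, either the time intervals are a positive distance apart, or they overlap and the difference of the paths has nonzero maximum and minimum on the overlap. Disjointness is therefore almost everywhere a continuous condition. Each term of the partition function converges, and the $k$th term is at most $C_B^k/k!$ with $C_B$ independent of $\eps$. Hence
\begin{equation}\label{box}
Z(B_\eps)\to\Xi(A,W).
\end{equation}

Next take $L$ to be a multiple of $W_\eps$, and tile $G_n$ by translates of $B_\eps$. Discarding the lines which do not lie within one box gives a lower bound on $Q_n$. Readmitting them with no exclusion at all gives an upper bound, larger by the exponential of their total weight.

To estimate this weight, fix the initial level and the steps of a line. Among the $W_\eps$ initial positions in a box, at most $2+\omega$ make the line leave the box, where $\omega$ is the oscillation of $l-pj$ along it. By Doob's inequality the mean of $\omega$ is at most $4\sqrt{Dn}$. The weight per box is thus at most
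\[
z^2n^2e^{|\tau|n}\bigl(2+4\sqrt{Dn}\bigr)\le C_A,
\]
where $C_A$ does not depend on $W$ or $\eps$. Consequently
\[
\ln Z(B_\eps)\le W_\eps\,(u_1+\dots+u_n)\le\ln Z(B_\eps)+C_A .
\]
By (\ref{conv}), $nf$ exceeds $u_1+\dots+u_n$ by an amount between $0$ and $f/\kappa$. By (\ref{apriori}), $W_\eps f/\kappa\le CW$ for small $\eps$. Since $nW_\eps f=(AW+o(1))F_\eps$, we find from (\ref{box}) that
\begin{equation}\label{squeeze}
\frac{\ln\Xi(A,W)}{AW}\le\liminf_{\eps\to0}F_\eps\le\limsup_{\eps\to0}F_\eps
\le\frac{\ln\Xi(A,W)}{AW}+\frac{C_A}{AW}+\frac CA .
\end{equation}
Taking the supremum on the left, and letting $W\to\infty$ and then $A\to\infty$ on the right, proves (\ref{limit}).

We turn to the derivatives. Let $U_i=\sqrt D\,\eps^{-3}u_n$ with $n=i\lceil\eps^{-2}\rceil$, $i=1,2,\dots$, regarded as a function of $(\mu,\ln h)$ on the square. By (\ref{conv}), (\ref{der}) and (\ref{apriori}),
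\[
\|F_\eps-U_i\|_{C^0}\le Ce^{-ci},\qquad\|U_i\|_{C^k}\le C_k\,i^k .
\]
The interpolation inequality $\|g\|_{C^k}^2\le C_k\|g\|_{C^0}\|g\|_{C^{2k}}$ then gives
\[
\|U_{i+1}-U_i\|_{C^k}\le C_k\,i^ke^{-ci/2}.
\]
Summing over $i$, we see that every $C^k$ norm of $F_\eps$ is bounded uniformly in $\eps$. By the Arzel\`a--Ascoli theorem, $F$ is infinitely differentiable, and (\ref{limit}) holds locally uniformly with all derivatives.

Finally, (\ref{scale}) implies $F_\eps(\mu,h)=\lambda^3F_{\lambda\eps}(\mu\lambda^{-2},h\lambda^{-5/2})$ for every $\lambda>0$. Therefore
\begin{equation}\label{hom}
F(\mu,h)=h^{6/5}\,\Phi(\mu h^{-4/5}),\qquad\Phi(x):=F(x,1).
\end{equation}
The definition of $F$ in (\ref{limit}) does not involve $p$. Choosing $\eps=D^{1/10}z^{2/5}$, that is $h=1$, we arrive at (\ref{main}).

\section{Analytic results for the critical region}

Let us first describe $\Phi$. It is convex and increasing, as a limit of such functions. The scaling limit of (\ref{sandwich}) is
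\begin{equation}\label{Phibounds}
\Phi_0(x)\le\Phi(x)\le\inf_{\sigma>0}\Bigl[\Phi_0(x+\sigma)+\frac1\sigma\Bigr].
\end{equation}

On the frozen side, $x=-a<0$, there is a better lower bound. Replace $\nu$ by $\lambda\nu$, with $0\le\lambda\le1$. Then $\partial_\lambda\ln\Xi$ is the $\nu$-integral, over $\gamma\subset B$, of the probability that no path of the gas meets $\gamma$. The intensity of the gas is at most $\lambda\nu$. A union bound and integration over $\lambda$ show that $\ln\Xi$ is at least the $\nu$-measure of the paths in $B$, minus half the measure of the ordered pairs in $B$ which meet.

For large boxes the first quantity tends to $1/a$ per unit area. To bound the second, let $\theta$ be the length of the common time interval of the two paths. Their parts before and after this interval contribute a factor $2/a$ each. The relative positions for which they meet have measure equal to the range of their difference, whose mean is $4\sqrt{\theta/\pi}$. The measure of meeting pairs per unit area is therefore at most
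\[
\frac4{a^2}\int_0^\infty e^{-2a\theta}\,4\sqrt{\theta/\pi}\;d\theta=2\sqrt2\,a^{-7/2}.
\]
Combining this with (\ref{Phibounds}) at $\sigma=a$, we get
\begin{equation}\label{frozen}
\frac1a-\frac{\sqrt2}{a^{7/2}}\le\Phi(-a)\le\frac1a .
\end{equation}
In particular $\Phi>0$ everywhere. Taking $a=2$ in (\ref{frozen}), and $\sigma=4/3$ or $\sigma=x^{-1/4}$ in (\ref{Phibounds}), gives
\begin{equation}\label{values}
\frac38\le\Phi(0)\le\frac54,\qquad\Phi(x)=\frac{2\sqrt2}{3\pi}x^{3/2}+O(x^{1/4})\quad(x\to+\infty).
\end{equation}

The first two derivatives of $\Phi$ are strictly positive. If $\Phi'$ vanished at some point, convexity would make $\Phi$ a positive constant to the left of it, contrary to (\ref{frozen}). Further, the Hessian of $F$ in $(\mu,\ln h)$ is positive semidefinite. At $h=1$ it has a diagonal entry $\Phi''$ and the off-diagonal entry $\frac25\Phi'-\frac45x\Phi''$. Thus $\Phi''=0$ would force $\Phi'=0$.

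More follows from complex activities. Consider functions $g$ which are holomorphic for $\mathrm{Re}\,h>0$, real for $h>0$, and satisfy $\mathrm{Re}\,g'\ge0$. Harnack's inequality bounds $|g'|$ on any compact set by a constant times $g(2)-g(1)$. By Vitali's theorem, a sequence of such functions which converges for $h>0$ converges with all derivatives to a function of the same class. Since $\partial_z\ln Q_n=\sum_vR_v$, this class contains the finite-volume pressures, and hence $F_\eps(\mu,\cdot)$ and $F(\mu,\cdot)$.

There are three consequences. First, (\ref{hom}) with $\mu=\pm1$ shows that $\Phi$ is real-analytic for $x\neq0$. Second, $\partial_hF$ is either positive for all $h>0$ or identically zero, and the latter is excluded by $F\sim\Phi(0)h^{6/5}$ at large $h$. Hence
\begin{equation}
\Psi(x):=\tfrac12\,\partial_hF(x,1)=\tfrac35\Phi(x)-\tfrac25x\Phi'(x)>0 .
\end{equation}
Third, as $\delta\to0$ the functions $F(1,\delta h)$ and $\delta^{-2}F(-1,\delta h)$ tend to $\Phi_0(1)$ and $h^2$, by (\ref{values}) and (\ref{frozen}). Their derivatives converge as well, so that
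\begin{equation}\label{tails}
\Phi''(x)\sim\frac1{\pi\sqrt{2x}}\quad(x\to+\infty),\qquad
\Phi''(x)\sim\frac2{|x|^3}\quad(x\to-\infty).
\end{equation}
Thus $\Phi''$ is a smooth positive function which attains a finite maximum.

We now return to the lattice. The number of dimers of types $t_1,t_2$ per cell is $\partial_\tau f$, and its variance per cell is $\chi=\partial_\tau^2f$. The probability of a monomer at a given site is $\rho=\frac12z\partial_zf$. As $z\to0$ with $x$ bounded,
\begin{equation}\label{obs}
\begin{aligned}
\partial_\tau f&\sim D^{-2/5}z^{2/5}\,\Phi'(x),\\
\chi&\sim D^{-3/5}z^{-2/5}\,\Phi''(x),\\
\rho&\sim D^{-1/5}z^{6/5}\,\Psi(x).
\end{aligned}
\end{equation}

For the thermodynamic interpretation, let the two lighter bonds cost the same energy $\Delta$, as in [13]. Then $t_1=t_2=e^{-\Delta/kT}$, $D=1/4$ and $\tau=\ln2-\Delta/kT$. At fixed $z$ the specific heat per site is $C/k=\frac12(\Delta/kT)^2\chi$, and so
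\begin{equation}\label{heat}
\frac Ck\sim2^{1/5}(\ln2)^2\,z^{-2/5}\;\Phi''\bigl(2^{2/5}\,\tau\,z^{-4/5}\bigr).
\end{equation}
If $z$ is itself a Boltzmann factor, the additional terms are $O(z^{2/5}|\ln z|)$ and (\ref{heat}) is unchanged. For large positive $x$, (\ref{tails}) turns the right side into $(\ln2)^2/(\pi\sqrt{2\tau})$. This is the singular part of the close-packed specific heat, formula (5.12) of [1].

It remains to discuss correlations. Write $j_v$ for the level of a vertex $v$. At fixed $z>0$, (\ref{rec}) gives $R_v\le1/z$, so a trace stops at each step with probability at least $z^2/(z^2+1+e^\tau)$. Covariances therefore decay exponentially, uniformly in the volume, and the relations below pass to the unique infinite-volume state [8]. The map $(j,l)\to(n+1-j,-l)$, combined with exchange of colours, is a symmetry of $G_n$. Hence (\ref{kill}) holds in both directions, and (\ref{cov}) gives, for all weights,
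\begin{equation}\label{decay}
\sum_{v:\,|j_v-j_u|>d}|\Cov(m_u,m_v)|\le2\rho\,(1-\kappa)^d .
\end{equation}
For bounded $x$ the rate $\kappa$ is of order $z^{4/5}$, which improves on the order $z$ of the general bounds.

The exponent $4/5$ is exact. Assign the charge $q_v=m_v$ to white vertices and $q_v=-m_v$ to black ones. Then $\sum_vq_v=0$, while $\sum_vj_vq_v$ is the total number of steps of the lines. By (\ref{HL}), $\Cov(q_u,q_v)\le0$ for all $u\ne v$. Neutrality therefore yields two sum rules,
\[
\sum_{v\neq u}|\Cov(m_u,m_v)|=\rho(1-\rho),\qquad
\sum_{v}(j_v-j_u)^2\,|\Cov(m_u,m_v)|=\chi .
\]
The square of the second-moment correlation length $\xi$, measured in levels, is the second sum divided by the first. From (\ref{obs}),
\begin{equation}\label{xi}
\xi\sim D^{-1/5}\,z^{-4/5}\sqrt{\Phi''(x)/\Psi(x)} ,
\end{equation}
with an amplitude which is finite and positive for every $x$.

\section{Conclusions}

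The exact solution of the hexagonal dimer model describes the edge $z=0$ of a two-parameter critical region. We have proved that this region is governed by a single function $\Phi$, the same for every point of the critical line $t_3=t_1+t_2$. The free energy, the line density, the specific heat and the longitudinal correlation length scale there as $z^{6/5}$, $z^{2/5}$, $z^{-2/5}$ and $z^{-4/5}$, in agreement with the predictions of [10,11]. The free-fermion solution enters only through the bound (\ref{sandwich}). The estimate (\ref{conv}) converts that bound into a correlation length of the correct order.

The function $\Phi$ is determined by (\ref{limit}), but we have no closed form for it. At the single point $x=0$ we have shown it to be infinitely differentiable, and not that it is analytic. The correlation length transverse to the lines, which should be of order $z^{-2/5}$, has not been treated.

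\end{document}
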